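\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Lo}{\mathbb{L}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\cd}{cd}

\begin{document}
\title[Uniformization of Conformally Flat Submanifolds]
{Uniformization of Compact Conformally Flat Submanifolds in Low Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact conformally flat submanifold
$f\colon M^n\to\Sp^{n+p}$ with $p\le n-3$ is the boundary at infinity of a
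complete hyperbolic submanifold. That is, the developing map of $M^n$ is
injective, its holonomy group $\Gamma$ is torsion-free and convex cocompact,
and $f$ extends to a proper $C^1$ isometric immersion of
$\Hy^{n+1}/\Gamma$ into $\Hy^{n+p+1}$. The cohomological dimension of $\Gamma$
is at most $p$. Conversely, every torsion-free convex cocompact group of
isometries of a real hyperbolic space occurs for some $p$ and all large $n$.
\end{abstract}

\maketitle

\section{Introduction}

Riemannian manifolds $M^n$, $n\ge3$, that are locally conformal to the round
sphere are called \emph{conformally flat}. Kuiper \cite{Ku} showed that the
local charts of such a manifold fit together into a conformal immersion of its
universal cover into $\Sp^n$, the \emph{developing map}. If this map is
injective, then $M^n$ is the quotient of a domain of $\Sp^n$ by a discrete group
of M\"obius transformations. Injectivity fails in general, for instance for the
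product of a circle with a compact hyperbolic manifold. Schoen and Yau
\cite{SY} derived it from assumptions on the scalar curvature.

The study of conformally flat submanifolds goes back to Cartan \cite{Ca}, who
proved that conformally flat hypersurfaces of dimension $n\ge4$ have a principal
curvature of multiplicity at least $n-1$. The compact ones were described by
do Carmo, Dajczer and Mercuri \cite{CDM}. Their conformal structure was
determined by Pinkall \cite{Pi}: they are classical Schottky manifolds (see also
\cite{Su}).

Cartan's theorem was extended by Moore \cite{Mo2} to every codimension
$p\le n-3$, and in that range Dajczer and Florit \cite{DF} gave a local
description of the generic submanifolds. The main global result is also in
\cite{Mo2}: a compact conformally flat submanifold has the homotopy type of a
complex with no cells of dimension $p<k<n-p$. This restricts the topology only
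if $n\ge 2p+2$, and it says nothing about the conformal structure. Conformal
immersions of compact space forms were studied in \cite{Mo3}.

The problem addressed here is to find the counterpart of Pinkall's
uniformization in the whole range $p\le n-3$. We show that the developing map of
a compact conformally flat submanifold $f\colon M^n\to\Sp^{n+p}$ is then always
injective. Moreover, $M^n$ is the conformal boundary of a convex cocompact
hyperbolic manifold $X^{n+1}$, and $f$ is the boundary value of an isometric
immersion of $X^{n+1}$ into $\Hy^{n+p+1}$. Together with a converse, this
determines which groups are fundamental groups of such submanifolds. They are
exactly the torsion-free convex cocompact groups of isometries of real
hyperbolic spaces.

Our starting point is the method used by Chion and Tojeiro \cite{CT} for
conformal deformations of hypersurfaces. They replace two conformal immersions
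by their isometric light-cone representatives and combine the two second
fundamental forms into a flat bilinear form. The isotropic vectors of this form
then detect whether one immersion is a composition of the other. We apply this
to the pair formed by $f$ and the developing map. In Section \ref{s:light} the
isotropic vector provides, at each point, a Lorentzian embedding that carries
one representative to the other up to first order. This yields a convexity
property for the quotients of their height functions.

The passage from this pointwise information to a global statement is made in
Section \ref{s:dev}. We show that a suitable quotient of height functions has a
single peak, by sweeping out the universal cover with its superlevel sets, as in
the proofs of the convexity theorems of Hadamard type (see \cite{CL}). The
injectivity of the developing map follows, as well as an inequality that
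compares the chords of the two immersions.

In Section \ref{s:ext} that inequality is used to extend $f$ to hyperbolic
space. The definition of the extension is modelled on the Kirszbraun--Valentine
theorem \cite{Va} and on the circumcenter extension of Biswas \cite{Bi}. The
holonomy group is studied in Section \ref{s:group}, and the results are
assembled in Section \ref{s:unif}.

To our knowledge, neither the injectivity of the developing map nor the
convex cocompactness of the holonomy was known for any $p\ge2$. For $p=1$,
Pinkall's description of the group is finer than ours. The theorem is false for
$p=n-1$, as the Clifford torus in $\Sp^{2n-1}$ shows. Our argument does not
cover the remaining value $p=n-2$.

\section{Preliminaries}

Let $\Lo^{m+2}$ be the Minkowski space of signature $(-,+,\dots,+)$, and let
$e=(1,0,\dots,0)$. We denote by $\V^{m+1}$ the cone of nonzero future light-like
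vectors, and identify its set of rays with $\Sp^m$. For a future causal vector
$v$ we write $|v|=\sqrt{-\ip vv}$, whereas $\|\cdot\|$ stands for Riemannian
norms. The future vectors with $|v|=1$ form the hyperbolic space $\Hy^{m+1}$,
which is compactified by $\Sp^m$. The group $O^+(m+1,1)$ acts by isometries on
the former and by M\"obius transformations on the latter.

Nonzero future causal vectors satisfy $-\ip vw\ge|v||w|$, with equality only if
they are proportional. We also use that, for $b_k\in\Hy^{m+1}$ and
$v_k\to v$ in $\V^{m+1}$,
\begin{equation}\label{e:horo}
\ip{v_k}{b_k}\to0\quad\text{implies that $b_k$ tends to the ray of $v$.}
\end{equation}

Let $f\colon M^n\to\Sp^m$ be a conformal immersion whose induced metric is
$\lambda^2$ times that of $M^n$. Its \emph{isometric light-cone representative}
is the isometric immersion $F=\lambda^{-1}(1,f)\colon M^n\to\V^{m+1}$. The
position vector $F$ is normal, and the second fundamental form of $F$ in
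$\Lo^{m+2}$ satisfies
\begin{equation}\label{e:pos}
\ip{\alpha^F(X,Y)}{F}=-\ip XY .
\end{equation}

A discrete subgroup $\Gamma\subset O^+(m+1,1)$ has a limit set
$\Lambda(\Gamma)\subset\Sp^m$ and a domain of discontinuity
$\Omega(\Gamma)=\Sp^m\smallsetminus\Lambda(\Gamma)$. It acts properly
discontinuously on $\Hy^{m+1}\cup\Omega(\Gamma)$, and it is \emph{convex
cocompact} if the quotient is compact (see \cite{Bo}). In that case $\Gamma$ is
word hyperbolic and its boundary is homeomorphic to $\Lambda(\Gamma)$.

A symmetric bilinear form $\beta\colon V\times V\to W$ is \emph{flat} with
respect to a possibly indefinite inner product on $W$ if
$$
\ip{\beta(X,Y)}{\beta(Z,U)}=\ip{\beta(X,U)}{\beta(Z,Y)}
$$
for all $X,Y,Z,U\in V$. Write $\beta_X=\beta(X,\cdot\,)$. The following fact is
due to Moore \cite{Mo1}.

\begin{lemma}\label{l:regular}
If $\beta$ is flat and $\beta_X$ has maximal rank, then
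$\beta(Z,Y)\in\Img\beta_X\cap(\Img\beta_X)^\perp$ for all $Y\in\ker\beta_X$ and
$Z\in V$.
\end{lemma}

\begin{proof}
For $t\ne0$ we have $\beta(Z,Y)=t^{-1}\beta_{X+tZ}Y\in\Img\beta_{X+tZ}$. These
subspaces converge to $\Img\beta_X$ as $t\to0$, because the rank is maximal.
Moreover, $\ip{\beta(Z,Y)}{\beta(X,U)}=\ip{\beta(Z,U)}{\beta(X,Y)}=0$.
\end{proof}

\section{Light-cone representatives of conformally flat submanifolds}
\label{s:light}

Here we compare a conformally flat submanifold with its developing map at a
single point. From now on, $M^n$ is a compact connected conformally flat manifold
without boundary and $f\colon M^n\to\Sp^{n+p}$ is a conformal immersion with
$1\le p\le n-3$. We endow $M^n$ and its universal cover $\tilde M$ with the metric
induced by $f$. Let
$$
F=(1,f)\colon\tilde M\to\V^{n+p+1}\quad\text{and}\quad
G\colon\tilde M\to\V^{n+1}
$$
be the isometric light-cone representatives of $f$ and of the developing map.
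The map $F$ is invariant under $\pi_1(M)$. The map $G$ is equivariant with
respect to the holonomy homomorphism $\pi_1(M)\to O^+(n+1,1)$, whose image we
call $\Gamma$.

\subsection{Structure of the second fundamental form}

Let $\xi$ be the light-like normal vector field of $G$ with $\ip G\xi=-1$. By
\eqref{e:pos}, there is a symmetric tensor $P$ such that
\begin{equation}\label{e:sffG}
\alpha^G(X,Y)=P(X,Y)G+\ip XY\xi .
\end{equation}
The next result restates in the light cone the theorem of Moore \cite{Mo2}
mentioned in the introduction.

\begin{proposition}\label{p:T}
For each $x\in\tilde M$ there is a linear isometric embedding
$T_x\colon\Lo^{n+2}\to\Lo^{n+p+2}$ such that $T_xG(x)=F(x)$ and $T_xG_*=F_*$ at
$x$, and such that
$$
\gamma=\alpha^F-T_x\circ\alpha^G
$$
takes values in $(\Img T_x)^\perp$. Moreover, the subspace
$\Delta_x=\{Y:\gamma(Y,\cdot\,)=0\}$ has dimension at least $n-p$.
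\end{proposition}

\begin{proof}
Define $\beta(X,Y)=\alpha^F(X,Y)-P(X,Y)F$ at $x$. It takes values in the normal
space of $F$, which is Lorentzian of dimension $p+2$. By \eqref{e:pos} and
\eqref{e:sffG},
$$
\ip{\beta(X,Y)}{\beta(Z,U)}=\ip{\alpha^F(X,Y)}{\alpha^F(Z,U)}
-\ip{\alpha^G(X,Y)}{\alpha^G(Z,U)} .
$$
Hence $\beta$ is flat by the Gauss equations of $F$ and $G$. Also,
$\ip{\beta(X,Y)}F=-\ip XY$.

Let $\beta_X$ have maximal rank. Since $n>p+2$, its kernel contains a unit vector
$Y$. By Lemma \ref{l:regular}, all the vectors $\beta(Y,Z)$ lie in an isotropic
subspace, whose dimension is at most one. Therefore $\eta=\beta(Y,Y)$ is
light-like, $\ip\eta F=-1$ and $\beta(Y,Z)=\ip YZ\eta$. By flatness,
$$
\ip\eta{\beta(Z,U)}=\ip{\beta(Y,Z)}{\beta(Y,U)}=0 .
$$
It follows that $\gamma=\beta-\ip\cdot\cdot\,\eta$ is a flat form with values in
the orthogonal complement of $\{F,\eta\}$ in the normal space. This complement is
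positive definite of dimension $p$. Lemma \ref{l:regular} applied to $\gamma$
gives $\dim\Delta_x\ge n-p$. Finally, define $T_x$ by the two conditions in the
statement and $T_x\xi=\eta$.
\end{proof}

\subsection{Comparison of height functions}

Given future time-like vectors $b\in\Lo^{n+2}$ and $c\in\Lo^{n+p+2}$, consider
the positive functions $q_b=-\ip Gb$ and $u_c=-\ip Fc$ on $\tilde M$, and set
$$
h_{b,c}=\log\frac{u_c}{|c|}-\log\frac{q_b}{|b|}.
$$
The vector $b$ is determined by $|b|$ and the first-order jet of $q=q_b$ at any
point, for
\begin{equation}\label{e:b}
b=-G_*\nabla q+q\,\xi+\frac{\|\nabla q\|^2+|b|^2}{2q}\,G .
\end{equation}
From $\Hess q=-\ip{\alpha^G}b$ we then get
\begin{equation}\label{e:hessq}
\Hess q=qP+\frac{\|\nabla q\|^2+|b|^2}{2q}\,\ip\cdot\cdot .
\end{equation}

\begin{proposition}\label{p:hess}
The function $h=h_{b,c}$ has the following properties:
\begin{enumerate}[(i)]
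\item For each $\delta>0$ there is $\epsilon>0$ such that
$\Hess h\ge\epsilon\ip\cdot\cdot$ on $\Delta_x$ at every point $x$ where
$h\le-\delta$ and $\|\nabla h\|\le\epsilon$.
\item If $h$ has a local maximum at $x$, then $h(x)\ge0$. If in addition
$h(x)=0$ and $|b|=|c|$, then $c=T_xb$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x$ and write $c=T_xc_x+c^\perp$ with $c^\perp\perp\Img T_x$. Then $c_x$ is
future time-like and $|c_x|^2=|c|^2+\|c^\perp\|^2$. By Proposition \ref{p:T}, the
functions $u=u_c$ and $q_{c_x}$ have the same value and gradient at $x$, and
their Hessians agree on $\Delta_x$. Put $a=\nabla\log u$ and $w=\nabla h$, so that
$\nabla\log q_b=a-w$ and $|b|/q_b=e^h|c|/u$. Applying \eqref{e:hessq} to $c_x$
and to $b$, we obtain for a unit vector $X\in\Delta_x$ that
\begin{equation}\label{e:hessh}
\Hess h(X,X)=\frac{|c_x|^2-e^{2h}|c|^2}{2u^2}+E,
\end{equation}
where
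$$
E=\ip aw-\tfrac12\|w\|^2-2\ip aX\ip wX+\ip wX^2 .
$$
The function $u$ descends to the compact manifold $M^n$, so $u$ and $\|a\|$ are
bounded. Since $|c_x|\ge|c|$ and $|E|\le3\|a\|\|w\|+\|w\|^2$, part (i) follows.

At a local maximum $E=0$, and \eqref{e:hessh} gives
$e^{2h}|c|^2\ge|c_x|^2\ge|c|^2$. Thus $h(x)\ge0$. If $h(x)=0$ and $|b|=|c|$, then
$c^\perp=0$ and $|c_x|=|b|$, and $q_{c_x}$ and $q_b$ have the same first-order jet
at $x$. Hence $c_x=b$ by \eqref{e:b}.
\end{proof}

\section{The developing map}\label{s:dev}

The goal of this section is the following result. The main difficulty is that
the functions $h_{b,c}$ are not known beforehand to be proper, or even bounded
from above.

\begin{proposition}\label{p:dev}
The developing map is injective, and
\begin{equation}\label{e:chord}
-\ip{F(x)}{F(y)}\le-\ip{G(x)}{G(y)}\quad\text{for all}\;\;x,y\in\tilde M .
\end{equation}
Moreover, the sets $\{h_{b,c}\ge m\}$ are compact for all $b$, $c$ and
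$m\in\R$, and there exist $b$, $c$ and $\delta>0$ such that
$\{h_{b,c}>-\delta\}$ is nonempty and contained in an embedded ball.
\end{proposition}

We first show that one isolated peak of $h_{b,c}$ excludes all others.

\begin{lemma}\label{l:peak}
Let $h=h_{b,c}$ and $\delta>0$. If $\{h>-\delta\}$ has a relatively compact
connected component $C$, then $C=\{h>-\delta\}$, and $\{h\ge m\}$ is compact for
every $m\in\R$.
\end{lemma}

\begin{proof}
For $m\le-\delta$, let $C_m$ be the component of $\{h>m\}$ that contains $C$. We
call $m$ \emph{good} if $C_m$ is relatively compact and $h\le-\delta$ on
$C_m\smallsetminus C$. The value $-\delta$ is good, and the good values form an
interval. Observe that
\begin{equation}\label{e:good}
C_{m'}\cap\{h>m\}=C_m\quad\text{if $m'$ is good and $m'\le m\le-\delta$.}
\end{equation}
Indeed, a component of $\{h>m\}$ that meets $C_{m'}$ is contained in it, and so
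contains a local maximum of $h$. This point belongs to $C$ by
Proposition \ref{p:hess}(ii).

Every point of $\tilde M$ can be joined to $C$ by a path, and hence lies in some
$C_m$. In view of \eqref{e:good}, it suffices to prove that all $m\le-\delta$ are
good. Suppose that the infimum $m_*$ of the good values is finite, and let
$W=C_{m_*}$.

\medskip
\noindent\emph{Step 1: The value $m_*$ is good.} We may assume that
$m_*<-\delta$. Then $W$ is the union of the sets $C_m$ with $m>m_*$, so
$h\le-\delta$ on $W\smallsetminus C$. It remains to show that $W$ is bounded.

Since $\tilde M$ covers a compact manifold, there are $r,A>0$ such that, for
every $z$, the function $\rho_z=d(z,\cdot\,)^2$ is smooth on the closed ball
$\bar B(z,r)$, with gradient and Hessian bounded by $A$. Let $\epsilon$ be given by
Proposition \ref{p:hess}(i), and fix $\sigma>0$ with $\sigma A<\epsilon$.

Take $z\in W$ with $d(z,C)>r$, and let $z'$ maximize $h-\sigma\rho_z$ on the
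compact set $\bar W\cap\bar B(z,r)$. Then $h(z')\ge h(z)>m_*$, hence
$z'\in W\smallsetminus C$ and $h(z')\le-\delta$. If $z'$ were an interior point of
the ball, we would have $\|\nabla h\|\le\sigma A$ and
$\Hess h\le\sigma A\ip\cdot\cdot$ at $z'$, against
Proposition \ref{p:hess}(i). Therefore $d(z,z')=r$ and $h(z')>m_*+\sigma r^2$.
By \eqref{e:good}, the point $z'$ lies in $C_m$, where
$m=\min\{m_*+\sigma r^2,-\delta\}$. Thus $W$ is contained in the closed
$r$-neighborhood of the bounded set $C_m$.

\medskip
\noindent\emph{Step 2: Each $z\in\partial W$ has a neighborhood $N$ such that
$N\cap\{h\ge m_*\}\subset\bar W$.} We have $h(z)=m_*$, and the assertion is clear
if $z$ is a regular point of $h$. Otherwise, $\Hess h$ is positive definite on a
plane at $z$, because $n-p\ge2$. Choose coordinates
$(s,t)\in\R^2\times\R^{n-2}$ centered at $z$ and $r_1>0$ so that $h$ is strictly
convex in $s$ for $\|s\|,\|t\|\le r_1$. Then $h(s,0)>m_*$ for $\|s\|=r_1$. Hence
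there is $r_2\in(0,r_1)$ such that $h>m_*$ on the \emph{connected} set
$$
\Sigma=\{\|s\|=r_1,\;\|t\|\le r_2\}.
$$
Let $N=\{\|s\|<r_1,\;\|t\|<r_2\}$. Starting at any point of $N$, move along a ray
of its $s$-plane on which the initial derivative of $h$ is nonnegative. By strict
convexity, $h$ increases strictly until the ray reaches $\Sigma$. Consequently,
$N\cap\{h>m_*\}$ lies in the component of $\{h>m_*\}$ that contains $\Sigma$, and
$N\cap\{h\ge m_*\}$ lies in its closure. That component is $W$, since $N$ meets
$W$.

\medskip
By the two steps, $\bar W$ has a compact neighborhood $O$ with
$O\cap\{h\ge m_*\}=\bar W$. In particular, $h<m_*$ on the compact set
$\partial O$, and $h\le-\delta$ on $O\smallsetminus C$. If $m<m_*$ is close to
$m_*$, then $C_m\subset O$, and so $m$ is good. This contradicts the definition
of $m_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dev}]
Fix distinct points $x,y\in\tilde M$ and a number $r>1$. Since $F$ and $G$ are
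isometric immersions into light cones, both $-\ip{F(z)}{F(y)}$ and
$-\ip{G(z)}{G(y)}$ are asymptotic to $d(z,y)^2/2$ as $z\to y$. Hence there is a
small embedded closed ball $B$ about $y$, with $x\notin B$, such that
$$
0<-\ip{F(z)}{F(y)}\le-\sqrt r\,\ip{G(z)}{G(y)}
\quad\text{for all}\;\;z\in\partial B .
$$
Let $e'\in\Lo^{n+2}$ be a future time-like vector with $q_{e'}(y)=1$, and recall
that $u_e=1$. For $t>0$ set
$$
c=F(y)+r^2t\,e,\qquad b=G(y)+t\,e',\qquad h=h_{b,c}.
$$
Then $|c|^2=2r^2t+O(t^2)$ and $|b|^2=2t+O(t^2)$, so $|c|/|b|\to r$ as $t\to0$.
Since $u_c(y)=r^2q_b(y)$, we have
$$
\lim_{t\to0}h(y)=\log r\quad\text{and}\quad
\limsup_{t\to0}\,\max_{\partial B}h\le-\tfrac12\log r .
$$
Let $\delta=\frac14\log r$. For all small $t$, the component of $\{h>-\delta\}$
through $y$ is contained in $B$. By Lemma \ref{l:peak}, the whole set
$\{h>-\delta\}$ is contained in $B$, and the superlevel sets of $h$ are compact.
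Any two of the functions $h_{b,c}$ differ by a bounded function, so the last
sentence of the proposition is proved.

We also obtain $h(x)<0$ for all small $t$, that is,
\begin{equation}\label{e:t}
-\ip{F(x)}{F(y)}+r^2t<\frac{|c|}{|b|}
\bigl(-\ip{G(x)}{G(y)}+t\,q_{e'}(x)\bigr).
\end{equation}
Letting $t\to0$ and then $r\to1$ gives \eqref{e:chord}. If $x$ and $y$ had the same
image under the developing map, then $\ip{G(x)}{G(y)}=0$. Dividing \eqref{e:t} by
$t$ and letting $t\to0$, we would get $r\le q_{e'}(x)$ for every $r>1$, which is
absurd.
\end{proof}

We henceforth identify $\tilde M$ with its image $\Omega\subset\Sp^n$. The
holonomy homomorphism is injective, the group $\Gamma$ acts freely and properly
discontinuously on $\Omega$, and $M^n=\Omega/\Gamma$. In particular, $\Gamma$ is
discrete.

\section{The Extension}\label{s:ext}

We now show that the embeddings $T_x$ are the differentials of a map defined on
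the whole of hyperbolic space.

\begin{proposition}\label{p:ext}
For each $b\in\Hy^{n+1}$ there is a unique $\varphi(b)\in\Hy^{n+p+1}$ such that
$u_{\varphi(b)}\le q_b$ on $\Omega$. The map
$\varphi\colon\Hy^{n+1}\to\Hy^{n+p+1}$ is a $\Gamma$-invariant $C^1$ isometric
immersion, and it extends continuously to $\Omega$ by $f$.
\end{proposition}

The proof is divided into three lemmas.

\begin{lemma}\label{l:exist}
The point $\varphi(b)$ exists and is unique. There are $x_i\in\Omega$ and $t_i>0$,
at most $n+p+3$ in number, such that
\begin{equation}\label{e:rep}
b=\sum_it_iG(x_i)\quad\text{and}\quad\varphi(b)=\sum_it_iF(x_i).
\end{equation}
Moreover, for all $b,b'\in\Hy^{n+1}$,
\begin{equation}\label{e:lip}
-\ip{\varphi(b)}{\varphi(b')}\le-\ip b{b'} .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{p:dev} applied to $h_{b,e}=-\log q_b$, the set
$\{F(x)/q_b(x):x\in\Omega\}\cup\{0\}$ is compact. Let $c$ maximize $-\ip vv$ over
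its convex hull $K$. Then $c$ is time-like, for $f$ is not constant.
Differentiating along the segment from $c$ to $v\in K$ gives
$-\ip cv\le|c|^2$. Thus $u_c\le|c|^2q_b$, that is, $h_{b,c}\le\log|c|$. The
function $h_{b,c}$ attains its maximum by Proposition \ref{p:dev}, and so
$|c|\ge1$ by Proposition \ref{p:hess}(ii).

By Carath\'eodory's theorem, $c=\sum t_iF(x_i)$ with at most $n+p+3$ terms, where
$t_i>0$ and $\sum t_iq_b(x_i)\le1$. Set $b_0=\sum t_iG(x_i)$. Then
\eqref{e:chord} yields
$$
1\le|c|\le|b_0|\le-\ip{b_0}b=\sum t_iq_b(x_i)\le1 .
$$
Hence $|c|=1$, $b_0=b$ and $u_c\le q_b$.

Suppose now that $b'\in\Hy^{n+1}$ and $c'\in\Hy^{n+p+1}$ satisfy
$u_{c'}\le q_{b'}$. Then
$$
-\ip c{c'}=\sum t_iu_{c'}(x_i)\le\sum t_iq_{b'}(x_i)=-\ip b{b'} .
$$
For $b'=b$ this forces $c'=c$. In general it is \eqref{e:lip}.
\end{proof}

Call $x\in\Omega$ a \emph{contact point} of $b$ if $u_{\varphi(b)}(x)=q_b(x)$. By
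Proposition \ref{p:hess}(ii), we have $\varphi(b)=T_xb$ at any such point. In any
representation of the form \eqref{e:rep} all the $x_i$ are contact points, because
$\sum t_iu_{\varphi(b)}(x_i)=1=\sum t_iq_b(x_i)$.

\begin{lemma}\label{l:diff}
The map $\varphi$ is differentiable at every $b$. If $x$ is one of the points of a
finite representation of the form \eqref{e:rep}, then $d\varphi_b$ is the
restriction of $T_x$ to $b^\perp$.
\end{lemma}

\begin{proof}
Assume that $x=x_1$ and write $T=T_x$. For $b'\in\Hy^{n+1}$ at a small distance
$\varepsilon$ from $b$, set $D=\varphi(b')-Tb'$. The map $\varphi$ is
$1$-Lipschitz by \eqref{e:lip}, so $D=O(\varepsilon)$. We have to prove that
$D=o(\varepsilon)$.

Since $Tb=\varphi(b)$, it follows from \eqref{e:lip} that
$$
-\ip{\varphi(b)}D=-\ip{\varphi(b)}{\varphi(b')}+\ip b{b'}=O(\varepsilon^2).
$$
By \eqref{e:rep}, this number is equal to $\sum t_iE_i$, where
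$E_i=u_{\varphi(b')}(x_i)-q_{b'}(x_i)\le0$. Therefore
$$
-\ip{F(x)}D=E_1=O(\varepsilon^2).
$$

Let $X$ be a unit tangent vector at $x$ and let $z=\exp_x(sX)$. By
Proposition \ref{p:T},
$$
F(z)=TG(z)+\tfrac12s^2\gamma(X,X)+O(|s|^3),
$$
and $\gamma(X,X)$ is orthogonal to $\Img T$. Hence
$$
-\ip{F(z)}D=u_{\varphi(b')}(z)-q_{b'}(z)+O(|s|^3)\le O(|s|^3).
$$
Inserting $F(z)=F(x)+sF_*X+O(s^2)$, we get
$$
-s\ip{F_*X}D\le O(|s|^3+\varepsilon^2+s^2\varepsilon).
$$
The choices $s=\pm\varepsilon^{2/3}$ give $\ip{F_*X}D=O(\varepsilon^{4/3})$.

The vectors $\varphi(b)$, $F(x)$ and $F_*X$ span $\Img T$. Thus the component
$D'$ of $D$ in $\Img T$ is $O(\varepsilon^{4/3})$. The other component $D''$ lies
in the positive definite subspace $(\Img T)^\perp$. Inequality \eqref{e:lip} says
that $\varphi(b')-\varphi(b)=T(b'-b)+D'+D''$ has Lorentzian square at most that of
$b'-b$. Consequently,
$$
\|D''\|^2\le-2\ip{T(b'-b)}{D'}-\ip{D'}{D'}=O(\varepsilon^{7/3}).
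$$
We conclude that $D=O(\varepsilon^{7/6})$.
\end{proof}

Let $T^b\colon\Lo^{n+2}\to\Lo^{n+p+2}$ be the linear isometric embedding that
sends $b$ to $\varphi(b)$ and coincides with $d\varphi_b$ on $b^\perp$.

\begin{lemma}\label{l:C1}
We have $T^b=T_x$ for every contact point $x$ of $b$, and $T^b$ depends
continuously on $b$.
\end{lemma}

\begin{proof}
Set $\hat b=b+G(x)$ and $\hat c=\varphi(b)+F(x)$. Then $|\hat b|=|\hat c|$ because
$x$ is a contact point, and $u_{\hat c}\le q_{\hat b}$ by \eqref{e:chord}. Hence
$\varphi(\hat b/|\hat b|)=\hat c/|\hat c|$. Adding $G(x)$ and $F(x)$ to
\eqref{e:rep} and dividing by $|\hat b|$, we obtain a representation for
$\hat b/|\hat b|$ in which both $x$ and $x_1$ appear. Lemma \ref{l:diff}, applied at
$\hat b/|\hat b|$ and at $b$, gives $T_x=T_{x_1}=T^b$.

Now let $b_k\to b$, and let $y_k$ be a contact point of $b_k$. The numbers
$q_{b_k}(y_k)=u_{\varphi(b_k)}(y_k)$ are bounded, hence so are the $q_b(y_k)$. By
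Proposition \ref{p:dev}, every subsequence of $(y_k)$ has a further subsequence
that converges in $\Omega$, and its limit $x$ is a contact point of $b$. The map
$T^{b_k}$ is determined by the conditions
$$
G(y_k)\mapsto F(y_k),\qquad G_*X\mapsto F_*X\;\;\text{at }y_k,\qquad
b_k\mapsto\varphi(b_k).
$$
Along that subsequence it therefore converges to $T_x=T^b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ext}]
By the three lemmas, $\varphi$ is a well-defined $C^1$ isometric immersion. It is
$\Gamma$-invariant by uniqueness, since $F$ is invariant and $G$ is equivariant.

Let $b_k\in\Hy^{n+1}$ tend to $x\in\Omega$. Write
$b_k=(\cosh r_k,\sinh r_k\,y_k)$ with $y_k\in\Sp^n$, so that $r_k\to\infty$ and
$y_k\to x$. Then
$$
u_{\varphi(b_k)}(y_k)\le q_{b_k}(y_k)=e^{-r_k}q_e(y_k)\to0 ,
$$
and $\varphi(b_k)\to f(x)$ by \eqref{e:horo}.
\end{proof}

\section{The Group $\Gamma$}\label{s:group}

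This section contains the properties of the holonomy group, followed by a
construction of examples.

\begin{proposition}\label{p:cocompact}
The group $\Gamma$ is torsion-free and convex cocompact, and
$\Omega=\Omega(\Gamma)$.
\end{proposition}

\begin{proof}
An element $g\in\Gamma$ of finite order fixes some $b\in\Hy^{n+1}$. From
$\varphi\circ g=\varphi$ we get $T^b\circ g=T^b$, so $g$ is the identity.

We claim that $(\Hy^{n+1}\cup\Omega)/\Gamma$ is compact. As $\Omega/\Gamma$ is
compact, it suffices to consider a sequence $b_k\in\Hy^{n+1}$. Take a
representation \eqref{e:rep} for $b_k$ with at most $n+p+3$ terms. Let $\tau_k$ be
its largest coefficient and $y_k$ the corresponding point. After applying
elements of $\Gamma$ and passing to a subsequence, we may assume that
$y_k\to y\in\Omega$, and that $\tau_k$ either is bounded or tends to infinity.

In the first case $\varphi(b_k)$ is bounded. The functions $q_{b_k}$ and
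$u_{\varphi(b_k)}$ have the same value and gradient at $y_k$. These are bounded,
and the value is bounded away from zero. Then $b_k$ is bounded by \eqref{e:b}. In
the second case, the identity $\sum t_iq_{b_k}(x_i)=1$ gives
$q_{b_k}(y_k)\le1/\tau_k\to0$, so $b_k\to y$ by \eqref{e:horo}. The claim is
proved.

Since $\Gamma$ acts properly discontinuously on $\Omega$, we have
$\Omega\subset\Omega(\Gamma)$. The image of $\Hy^{n+1}\cup\Omega$ in the Hausdorff
space $(\Hy^{n+1}\cup\Omega(\Gamma))/\Gamma$ is compact and dense, and hence is
the whole space.
\end{proof}

\begin{proposition}\label{p:top}
The domain $\Omega$ is $(n-p-1)$-connected. The cohomological dimension of
$\Gamma$ satisfies $\cd\Gamma\le p$, and the topological dimension of
$\Lambda(\Gamma)$ is at most $p-1$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:dev}, there are $h=h_{b,c}$ and $\delta>0$ such that
$\{h>-\delta\}$ lies in an embedded ball $B$. Take a continuous map
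$\sigma\colon\Sp^i\to\Omega$ with $i\le n-p-1$, and a number $m<-\delta$ with
$h\circ\sigma>m$. Approximate $h$ in the $C^2$ topology, on a neighborhood of the
compact set $\{h\ge m-1\}$, by a Morse function $h'$. By
Proposition \ref{p:hess}(i), if the approximation is close enough, then the critical
points of $-h'$ in $\{m-1\le h\le-\delta/2\}$ have index at least $n-p$. Choose
regular values $m'$ and $-\delta'$ of $h'$ close to $m-1/2$ and $-3\delta/4$,
respectively. Up to homotopy, $\{h'\ge m'\}$ is obtained from
$\{h'\ge-\delta'\}\subset B$ by attaching cells of dimension at least $n-p$.
Therefore $\sigma$ can be deformed into $B$, and is null-homotopic.

The manifold with boundary $Y=\Hy^{n+1}\cup\Omega$ is contractible, and $\Gamma$
acts on it freely with compact quotient. By Poincar\'e--Lefschetz duality,
$$
H^j(\Gamma;\Z\Gamma)=H^j_c(Y)=H_{n+1-j}(Y,\Omega)=\tilde H_{n-j}(\Omega),
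$$
which vanishes for $j>p$. For a group with a finite classifying space, $\cd\Gamma$
is the largest $j$ with $H^j(\Gamma;\Z\Gamma)\ne0$
\cite[Proposition VIII.6.7]{Br}. Thus $\cd\Gamma\le p$. Finally, the boundary of a
torsion-free word hyperbolic group has dimension $\cd\Gamma-1$, by a theorem of
Bestvina and Mess \cite{BM}.
\end{proof}

We end the section with a rotational construction, which shows that no further
restriction on the group holds for all $n$ and $p$. Given $n\ge k$, we regard
$O^+(k,1)$ as the subgroup of $O^+(n+1,1)$ that acts trivially on the second factor
of $\Lo^{n+2}=\Lo^{k+1}\oplus\R^{n-k+1}$.

\begin{proposition}\label{p:ex}
Let $\Gamma_0\subset O^+(k,1)$, $k\ge2$, be torsion-free and convex cocompact, with
limit set $\Lambda_0\subset\Sp^{k-1}$. There is $p\ge1$ such that, for every $n>k$,
the compact conformally flat manifold
$(\Sp^n\smallsetminus\Lambda_0)/\Gamma_0$ admits a conformal embedding into
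$\R^{n+p}$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the set of nonzero future causal vectors of $\Lo^{k+1}$ whose
rays do not belong to $\Lambda_0$. Then $\mathcal C/\Gamma_0$ is a principal
$\R_+$-bundle over a compact manifold with possibly empty boundary. Hence there is a
smooth $\Gamma_0$-invariant function $\tau>0$ on $\mathcal C$ that is homogeneous
of degree one. Its Lorentzian gradient satisfies $\ip{\nabla\tau}a=\tau(a)$, and
$\ip{\nabla\tau}{\nabla\tau}$ is bounded by compactness. For $\epsilon>0$, the
function $\Psi(a)=-\ip aa+\epsilon\tau^2(a)$ is positive and
$$
\tfrac14\ip{\nabla\Psi}{\nabla\Psi}
=\ip aa-2\epsilon\tau^2+\epsilon^2\tau^2\ip{\nabla\tau}{\nabla\tau}.
$$
This is negative if $\epsilon$ is small. Then $\Sigma=\{\Psi=1\}$ is a space-like
invariant hypersurface that meets each ray of $\mathcal C$ once, and
$\Sigma/\Gamma_0$ is a compact Riemannian manifold, possibly with boundary. By
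Nash's theorem \cite{Na}, there is an isometric embedding
$\iota\colon\Sigma/\Gamma_0\to\R^m$ for some $m\ge k$.

The set
$$
\Sigma_n=\{(a,z)\in\Sigma\times\R^{n-k+1}:\|z\|^2=-\ip aa\}
$$
is a smooth invariant section of $\V^{n+1}$ over
$\Sp^n\smallsetminus\Lambda_0$, so its induced metric $\ip{da}{da}+\|dz\|^2$ is
conformal to the round one. The map $(a,z)\mapsto(\iota(a),z)$ induces an isometric
embedding of the compact manifold $\Sigma_n/\Gamma_0$ into $\R^{m+n-k+1}$. Its
codimension $p=m-k+1$ does not depend on $n$.
\end{proof}

\section{The Uniformization}\label{s:unif}

The preceding sections combine into the main result of the paper. By
stereographic projection, it applies equally to submanifolds of Euclidean space.

\begin{theorem}\label{t:main}
Let $f\colon M^n\to\Sp^{n+p}$, $1\le p\le n-3$, be a conformal immersion of a
compact connected conformally flat manifold without boundary. Then:
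\begin{enumerate}[(i)]
\item The developing map is a diffeomorphism onto the domain of discontinuity
$\Omega$ of a torsion-free convex cocompact group $\Gamma\subset O^+(n+1,1)$, and
$M^n=\Omega/\Gamma$ is the conformal boundary of the complete hyperbolic manifold
$X^{n+1}=\Hy^{n+1}/\Gamma$.
\item There is a proper $C^1$ isometric immersion $X^{n+1}\to\Hy^{n+p+1}$ that
extends continuously to $M^n$ by $f$.
\item The domain $\Omega$ is $(n-p-1)$-connected, $\cd\Gamma\le p$ and
$\dim\Lambda(\Gamma)\le p-1$.
\item If $\lambda$ is the conformal factor of $f\colon\Omega\to\Sp^{n+p}$ with
respect to the round metric, then
$$
\|f(x)-f(y)\|^2\le\lambda(x)\lambda(y)\|x-y\|^2
\quad\text{for all}\;\;x,y\in\Omega .
$$
\end{enumerate}

Conversely, let $\Gamma$ be any torsion-free convex cocompact group of isometries
of a real hyperbolic space. Then there is $p$ such that, for all large $n$, some
compact conformally flat manifold $M^n$ with $\pi_1(M)\cong\Gamma$ embeds
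conformally into $\Sp^{n+p}$.
\end{theorem}

\begin{proof}
Part (i) follows from Propositions \ref{p:dev} and \ref{p:cocompact}. The map
$\varphi$ of Proposition \ref{p:ext} descends to $X^{n+1}$. It is proper, because
it extends continuously to the compact space $X^{n+1}\cup M^n$ and sends $M^n$ to
the sphere at infinity. This proves (ii). Part (iii) is
Proposition \ref{p:top}. Since $G(x)=\lambda(x)(1,x)$, part (iv) is
\eqref{e:chord}.

For the converse, apply Proposition \ref{p:ex} with $n\ge\max\{k+1,p+3\}$. The
domain $\Sp^n\smallsetminus\Lambda_0$ is connected, since $\Lambda_0$ lies in a
sphere of codimension at least two. By part (i) it is the universal cover of its
quotient, whose fundamental group is therefore $\Gamma$.
\end{proof}

\begin{corollary}
A group is the fundamental group of a compact conformally flat submanifold of
$\R^{n+p}$, for some dimension $n$ and codimension $1\le p\le n-3$, if and only if
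it is isomorphic to a torsion-free convex cocompact group of isometries of a real
hyperbolic space.
\end{corollary}

The last consequence gives topological obstructions in all codimensions up to
$n-3$, whereas the restriction on cells in \cite{Mo2} is void for $p\ge(n-1)/2$.

\begin{corollary}
Let $M^n$, $n\ge4$, be a compact connected manifold. Assume that $\pi_1(M)$
contains a nontrivial element of finite order, a copy of $\Z^2$, or a subgroup of
cohomological dimension at least $n-2$. Then no immersion of $M^n$ into
$\R^{2n-3}$ induces a conformally flat metric. This applies, in particular, to
every connected sum in which one summand is aspherical or is a nontrivial quotient
of $\Sp^n$.
\end{corollary}

\begin{proof}
Otherwise, by Theorem \ref{t:main}, the group $\pi_1(M)$ would be torsion-free and
word hyperbolic, with cohomological dimension at most $n-3$. Such a group has none
of the listed subgroups. For the last assertion, the fundamental group of a summand
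injects into $\pi_1(M)$, and that of a closed aspherical $n$-manifold has
cohomological dimension $n$.
\end{proof}

\end{document}
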